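\documentclass[11pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pp}{\mathbb P}\newcommand{\Ee}{\mathbb E}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\LE}{\operatorname{LE}}\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\tr}{\mathsf t}\newcommand{\sK}{\mathsf K}

\title{Universality of the local scaling limit\\ of uniform spanning forests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

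\begin{abstract}
We prove that the wired uniform spanning forest has one and the same local scaling limit on every vertex-transitive graph of at least quartic volume growth: the component of the root converges to the Brownian Kesten tree in the local rooted Gromov-weak topology. Intrinsic balls of radius $n$ have volume of order $n^2$ when the growth is faster than quartic, and of order $n^2(\log n)^{-1/3}$ when it is quartic. For the quartic case, which includes the discrete Heisenberg group, we extend the sharp logarithmic corrections for loop-erased random walk from $\Z^4$ to all such graphs, a problem raised by Hutchcroft and Sousi. On these graphs we also find the law of the tree distances between far-apart vertices. On a doubly logarithmic scale they converge to the coalescence times of Kingman's coalescent.
\end{abstract}

{\small\noindent\textit{2020 Mathematics Subject Classification.} Primary 60K35; Secondary 60G50, 60J80.\par
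\noindent\textit{Keywords.} Uniform spanning forest, loop-erased random walk, universality, Heisenberg group, Brownian Kesten tree, Kingman's coalescent.\par}

\section{Introduction}

\subsection{Motivation and background}

The branches of the wired uniform spanning forest (WUSF) of a transient graph are loop-erased random walks (LERWs), by Wilson's algorithm \cite{Wilson,BLPS}. When independent walks rarely meet, distant branches hardly interact, and a component should look like a critical branching tree conditioned to survive. The borderline case is dimension four. Liu \cite{Liu} recently confirmed this picture on $\Z^4$, showing that the tree converges locally to the Brownian Kesten tree after logarithmic corrections. The heuristic makes no use of the lattice, so the limit should be the same whenever the dimension is at least four. We prove this for all vertex-transitive graphs.

Earlier results of comparable generality concern exponents or finite graphs. Hutchcroft \cite{Hut} computed the mean-field exponents of the WUSF on a large class of high-dimensional graphs; see also \cite{BJ}. For finite graphs that mix quickly enough, the limit is the continuum random tree \cite{PR,ANS}, and Schweinsberg \cite{Sch} obtained the same limit on the four-dimensional torus. The local limit on $\Z^d$, $d\ge5$, was predicted in \cite{vdH} and in \cite[Remark~1.4]{Liu}. In dimensions two and three the limits are constructed differently \cite{LSW04,Kozma,ACHS}.

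At the critical dimension, the existing theory was built on $\Z^4$. Lawler \cite{Law95} found the correction $(\log n)^{-1/3}$ to the length of LERW, and Lawler, Sun and Wu \cite{LSW} made it sharp. Markering \cite{Mar} proved a law of large numbers for its capacity. The corrections for the tree were computed in \cite{HS,HH}. Hutchcroft and Sousi \cite[Section~1]{HS} predicted that these corrections are shared by all transitive graphs of quartic growth, including the Heisenberg group. They noted that one would first have to extend Lawler's theory to that setting. Theorem~\ref{thm:lerw} provides this extension, with a universal constant for the capacity.

Our proof takes none of the four-dimensional LERW theorems as input. It needs only standard heat-kernel bounds, and uses no local limit theorem or two-sided LERW. The estimate behind the exponent $1/3$ also determines how the rays of distant vertices merge. This gives a second limit theorem, Theorem~\ref{thm:kingman}, which we have not found in the literature even for $\Z^4$. It is an analogue of the theorem of Cox and Griffeath \cite{CG} on planar coalescing random walks.

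\subsection{Model and main results}

Let $X$ be an infinite, connected, locally finite, vertex-transitive graph with root $o$ and graph distance $d$. We assume throughout that
\begin{equation}\label{eq:growth}
\liminf_{r\to\infty}r^{-4}|B(o,r)|>0.
\end{equation}
By the theorems of Gromov and Trofimov \cite[Theorem~5.11]{Woess}, either $|B(o,r)|\asymp r^4$ or $|B(o,r)|\gtrsim r^5$. We call the first case \emph{critical} and the second \emph{high-dimensional}. The second includes all graphs of intermediate or exponential growth, whether unimodular or not.

Let $S$ and $W$ be independent simple random walks from $o$, with transition probabilities $p_t(x,y)$. Put
\[
g(k)=\sum_{t\ge k}p_t(o,o),\qquad Q(n)=\sum_{k=0}^n g(k).
\]
Then $Q(n)\asymp\log n$ in the critical case, while $Q(n)$ converges in the high-dimensional case. For a finite set $A$, let $\Cp(A)=\sum_{x\in A}\Pp_x(\tau_A^+=\infty)$, where $\tau_A^+$ is the first positive time in $A$. Write $\LE$ for chronological loop erasure.

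\begin{theorem}[Length and capacity of LERW]\label{thm:lerw}
There are constants $\alpha,\beta\in(0,\infty)$, depending on $X$, such that
\[
\frac{Q(N)^{1/3}}{N}\,|\LE(S[0,N])|\longrightarrow\alpha,\qquad
\frac{Q(N)}{N}\Cp(\LE(S[0,N]))\longrightarrow\beta
\]
in probability. In the critical case $\beta=1/3$, and
\[
\Pp\bigl(W[1,\infty)\cap\LE(S[0,N])=\varnothing\bigr)\sim\alpha\,Q(N)^{-1/3}.
\]
\end{theorem}

These constants fix the scales of time and volume:
\begin{equation}\label{eq:scales}
N_n=\bigl\lfloor \alpha^{-1}nQ(n)^{1/3}\bigr\rfloor,\qquad v_n=\beta\alpha^{-2}n^2Q(n)^{-1/3}.
\end{equation}
Let $\cU$ be the component of $o$ in the WUSF of $X$, with intrinsic distance $d_\cU$. Let $\cK$ be the Brownian Kesten tree, normalized so that its root ball of radius $T$ has mean volume $T^2/2$.

For a rooted metric space with a finite measure $m$, the \emph{$k$-point measure} is the image of $m^{\otimes k}$ under the map that records all distances between the root and the $k$ points. If the points carry labels, these are recorded too. Rooted Gromov-weak convergence means weak convergence of the $k$-point measures for every $k$. We say that convergence holds \emph{locally} if it holds for the root balls of every radius $T>0$.

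\begin{theorem}[Universal local limit]\label{thm:main}
For every vertex-transitive graph satisfying \eqref{eq:growth},
\[
\Bigl(\cU,\ n^{-1}d_\cU,\ v_n^{-1}\sum_{x\in\cU}\delta_x,\ o\Bigr)\Longrightarrow\cK
\]
in the local rooted Gromov-weak topology.
\end{theorem}

The law of the ball volume in $\cK$ is computed in \cite[Proposition~2.8]{Liu}, so we obtain the following.

\begin{corollary}[Volume of balls]
We have $|B_\cU(o,n)|/v_n\Longrightarrow V$, where $\Ee e^{-\lambda V}=\cosh^{-2}\sqrt{\lambda/2}$. In particular, $|B_\cU(o,n)|$ is of order $n^2(\log n)^{-1/3}$ in probability on every transitive graph of quartic growth.
\end{corollary}

Positions can be included when the walk has a scaling limit. Suppose that $X$ is a Cayley graph of a lattice in a Carnot group $E$. The main examples are $\Z^d\subset\R^d$ and the discrete Heisenberg group inside the real one. Let $\phi_n:X\to E$ be dilation by $N_n^{-1/2}$. Then $\phi_n(S_{\lfloor N_nt\rfloor})$ converges to a horizontal Brownian motion $\xi$ on $E$ \cite{Pap}.

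\begin{theorem}[Spatial limit]\label{thm:labels}
For such a graph satisfying \eqref{eq:growth}, Theorem~\ref{thm:main} holds with $\cU$ labelled by $\phi_n$ and $\cK$ labelled by the tree-indexed version of $\xi$.
\end{theorem}

In the critical case the WUSF is connected \cite[Section~9]{BLPS}, so we may ask for the tree distances between given vertices. In Kingman's coalescent \cite{Kingman}, every pair of blocks merges at rate one.

\begin{theorem}[Distances between far-apart vertices]\label{thm:kingman}
Suppose that $X$ is critical. Fix $k\ge2$ and let $x_1^n,\ldots,x_k^n$ satisfy $d(x_i^n,x_{i'}^n)=n^{1/2+o(1)}$ for all $i\ne i'$. Then
\[
\left(\frac13\log\frac{Q(d_\cU(x_i^n,x_{i'}^n))}{Q(n)}\right)_{i<i'}
\]
converges in law to the array of pairwise coalescence times of Kingman's coalescent on $\{1,\ldots,k\}$.
\end{theorem}

\begin{remark}
(a) On $\Z^4$ one has $Q(n)\sim4\pi^{-2}\log n$. The capacity in Theorem~\ref{thm:lerw} is then asymptotic to $\pi^2N/(12\log N)$, in agreement with \cite{LSW,Liu}, and Theorem~\ref{thm:labels} is \cite[Theorem~1.1]{Liu}. Theorem~\ref{thm:kingman} gives, for $s\ge1$,
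\[
\Pp\bigl(d_\cU(0,x)>|x|^{2s}\bigr)\longrightarrow s^{-1/3}\qquad(|x|\to\infty).
\]

(b) As in \cite{Liu}, the topology sees only the part of the tree that carries volume. We do not prove Hausdorff convergence, nor the extension to other graphs of the one-arm estimates in \cite{HS}.
\end{remark}

\subsection{Proof strategy}

\emph{Step 1: cut times.} Loop erasure acts independently on stretches of the walk separated by cut times. On $\Z^4$, cut times are produced using the exact order of a non-intersection probability \cite{Law91,LSW}. Here we use a second-moment argument at a well-chosen scale, followed by a recursion that squares the failure probability.

\emph{Step 2: a closed recursion.} The mean length of LERW per unit time is close to the probability $f_1$ that one walk escapes from it. The mean capacity per unit time is close to a probability $f_3$ that three walks escape. Over a range of scales in which $Q$ increases by $\Delta Q$, each walk hits the LERW with probability about $f_3\Delta Q$. Hence
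\[
\Delta\log f_1\approx-f_3\,\Delta Q,\qquad \Delta\log f_3\approx-3f_3\,\Delta Q,
\]
which gives $f_3\sim1/(3Q)$ and $f_1\sim\alpha Q^{-1/3}$. The idea of closing the problem on three walks is due to Lawler \cite{Law95} and is made sharp in \cite{LSW}. The link with capacity is used in \cite{Mar}. We evaluate the hitting probability by a last-exit decomposition and H\"older's inequality, and this is what frees the argument from the lattice.

\emph{Step 3: the attachment rate.} We follow the scheme of \cite{Liu}: vertices are sampled one at a time, and each new branch is generated by a walk from its attachment point. We show that the capacity of the exposed tree is asymptotically proportional to its length. Since capacity is subadditive, the escape probabilities must then be spread evenly along the tree. This one property identifies the attachment rate and shows that the branches do not screen each other.

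\emph{Step 4: iteration.} The law of large numbers for a new branch holds conditionally on any short initial segment. It therefore survives the conditioning to escape, and the property in Step~3 passes to the enlarged tree. This step uses neither mass transport nor the geometry of the limiting paths.

\emph{Step 5: merging of rays.} By Step~2, two rays merge with probability about $\Delta Q/(3Q)$ over a short range of scales. Simultaneous mergers are rare, and Theorem~\ref{thm:kingman} follows.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the random walk estimates and the facts about $\cK$ that we use. Section~\ref{sec:lerw} proves Theorem~\ref{thm:lerw}. Section~\ref{sec:campbell} proves Theorems~\ref{thm:main} and~\ref{thm:labels}, and Section~\ref{sec:kingman} proves Theorem~\ref{thm:kingman}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

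Implicit constants may depend on $X$ and on parameters that have been fixed. The letters $S,W,W^1,\ldots$ denote independent simple random walks, started at $o$ unless stated otherwise. The $\sigma$-field $\cF_t$ is generated by all these walks up to time $t$. We omit integer parts in time intervals. A path is identified with its vertex set where appropriate, and $|A|$ counts vertices. By transitivity, automorphism-invariant functions of $S$ on non-overlapping time intervals are independent, and their laws depend only on the lengths of the intervals.

At a large time scale $N$ we put $L=\log N$ and $\varpi=L^{-9/10}$. We let $\Lambda=\Lambda(N)$ be the least power of two exceeding $\exp((\log L)^2)$, so that $(\log\Lambda)/L=O(\varpi)$. A quantity is \emph{negligible} if it is $O(L^{-A})$ for every $A$. Negative powers of $\Lambda$ are negligible.

\subsection{Random walk and capacity}

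Let $G(x,y)=\sum_tp_t(x,y)$, so that $\Ee G(o,S_k)=g(k)$, and let $h(m)=\sup_{x,y}\sum_{t\ge m}p_t(x,y)$. Volume growth of order at least $r^D$ implies $\sup_{x,y}p_t(x,y)\lesssim t^{-D/2}$ \cite[Section~14]{Woess}. Thus $h(m)\lesssim m^{-1}$ always, and $h(m)\lesssim m^{-3/2}$ in the high-dimensional case.

If $X$ has polynomial growth, it is roughly isometric to a nilpotent Cayley graph. It therefore satisfies Gaussian heat-kernel bounds and the Harnack inequality \cite{HSC,Del}. In particular,
\begin{equation}\label{eq:diff}
\Ee\max_{t\le m}d(o,S_t)^2\lesssim m.
\end{equation}
In the critical case these results also give $g(m)\asymp1/m$ and, for some $\vartheta>0$,
\begin{equation}\label{eq:green}
G(x,y)\asymp(1+d(x,y))^{-2},\qquad |G(x,y')-G(x,y)|\lesssim\Bigl(\frac{d(y,y')}{d(x,y)}\Bigr)^{\vartheta}G(x,y),
\end{equation}
the second bound for $0<d(y,y')\le d(x,y)/2$. In both cases, for $2\le m\le m'$,
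\begin{equation}\label{eq:h}
h(m)\lesssim\frac{Q(m)}{m\log m},\qquad Q(m')-Q(m)\lesssim\log(2m'/m).
\end{equation}

For finite $A$ and $x\in A$, put $e_A(x)=\Pp_x(\tau_A^+=\infty)$, and regard $e_A$ as a measure on $A$. Let $\tau_A$ be the hitting time of $A$. The last-exit decomposition gives $\Pp_x(\tau_A<\infty)=\sum_yG(x,y)e_A(y)$ and
\begin{equation}\label{eq:late}
\Pp_x\bigl(S[m,\infty)\cap A\ne\varnothing\bigr)\le h(m)\Cp(A)\le h(m)|A|.
\end{equation}
Define
\[
\chi(A,B)=\sum_{x,y}e_A(x)G(x,y)e_B(y)=\sum_xe_A(x)\Pp_x(\tau_B<\infty).
\]
This quantity is symmetric, at most $\Cp(B)$, and increasing and subadditive in each argument. For $B\subset A$, summing $e_B(x)G(x,y)e_A(y)$ in two ways gives $\Cp(B)=\sum_{y}e_A(y)\Pp_y(\tau_B<\infty)$. Consequently
\begin{gather}
0\le\Cp(B)-e_A(B)\le\chi(B,A\setminus B)\qquad(B\subset A),\label{eq:screen}\\
\Cp(B\cup\{x\})-\Cp(B)=e_{B\cup\{x\}}(x)\,\Pp_x(\tau_B=\infty)\qquad(x\notin B).\label{eq:increment}
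\end{gather}
Since $G$ is positive definite, every measure $\nu$ on $A$ satisfies
\begin{equation}\label{eq:var}
\Cp(A)\ge2\nu(A)-\sum_{x,y}\nu(x)G(x,y)\nu(y).
\end{equation}
Applying this to $A\cup B$ with $\nu=e_A+e_B$ gives
\begin{equation}\label{eq:union}
\Cp(A\cup B)\ge\Cp(A)+\Cp(B)-2\chi(A,B).
\end{equation}
We also use $\Cp_r(A)=\sum_{x\in A}\Pp_x(\tau_A^+>r)$. It is subadditive, and by \eqref{eq:late},
\begin{equation}\label{eq:capr}
\Cp(A)\le\Cp_r(A)\le\Cp(A)\bigl(1+|A|h(r)\bigr).
\end{equation}

The next two lemmas adapt classical arguments on $\Z^4$; see \cite{Law91,ASS}.

\begin{lemma}[Capacity of the range]\label{lem:range}
For $m\ge2$ we have $\Ee\Cp(S[0,m])\ge m/(2Q(m))$. There is a constant $C_0$ such that
\[
\Pp\bigl(\Cp(S[0,m])>C_0m/Q(m)\bigr)\lesssim m^{-1/3}.
\]
Hence, for fixed $p\ge1$ and every event $B$,
\begin{equation}\label{eq:rangeB}
\Ee[\Cp(S[0,m])^p;B]\lesssim(m/Q(m))^p\bigl(\Pp(B)+m^{-1/4}\bigr).
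\end{equation}
\end{lemma}
\begin{proof}
The lower bound is \eqref{eq:var} with $\nu=(2Q(m))^{-1}\sum_{t\le m}\delta_{S_t}$. The upper bound is trivial if $Q$ is bounded, so assume that $X$ is critical.

Let $\tau^j$ be the exit time from $B(o,2^j)$. By \eqref{eq:diff} there is $\delta>0$ with the following property for all large $j$. With conditional probability at least $1/2$, the walk stays within distance $2^j-1$ of $S_{\tau^j}$ for the next $\delta4^j$ steps. These steps then precede $\tau^{j+1}$, and by \eqref{eq:green} they add a fixed positive amount to $\sum_tG(o,S_t)$. For $J=\lfloor\frac18\log_2m\rfloor$ we have $\Pp(\tau^J>m)\lesssim2^{4J}m^{-2}\le m^{-3/2}$. Comparison with a binomial variable therefore gives $\delta_1>0$ such that
\[
\Pp\Bigl(\sum_{t\le m}G(o,S_t)<\delta_1\log m\Bigr)\lesssim\frac1{\log m}.
\]
Let $A$ be the set of points $S_t$, $t\le m$, with $\sum_{s=t}^{t+m}G(S_t,S_s)\ge\delta_1\log m$. Then
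\[
\delta_1\log m\,\Cp(A)\le\sum_{s\le2m}\sum_{y}G(S_s,y)e_A(y)\le2m+1.
\]
The expected number of other points of $S[0,m]$ is $O(m/\log m)$. Hence $\Ee\Cp(S[0,m])\lesssim m/\log m$.

Finally, cover $[0,m]$ by $\lceil\sqrt m\rceil$ intervals of length $\lceil\sqrt m\rceil$. The sum of the capacities of the corresponding ranges has mean $O(m/\log m)$ and variance $O(m^{3/2})$. Subadditivity and Chebyshev's inequality give the tail bound.
\end{proof}

\begin{lemma}[Intersections]\label{lem:inter}
For arbitrary starting points and $2\le m\le m'$,
\[
\Pp\bigl(S[m,m']\cap W[0,\infty)\ne\varnothing\bigr)\lesssim\frac{\log(2m'/m)}{\log m}.
\]
Consequently, for every finite set $A$,
\begin{equation}\label{eq:cross}
\Ee\chi(A,S[0,m'])\lesssim m+\Cp(A)\frac{\log(2m'/m)}{\log m}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:late}, the path $S[k,2k]$ meets each of $W[0,k]$ and $W[k,\infty)$ with probability at most $h(k)\,\Ee\Cp(S[0,k])\lesssim1/\log k$. Sum over $k=m,2m,4m,\ldots$. For \eqref{eq:cross}, use $\chi(A,S[0,m])\le m+1$, and apply the first bound to walks $W$ started in $A$.
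\end{proof}

\subsection{Loop erasure, cut times and Wilson occupation}

For $0\le k\le\infty$ write $\gamma_k=\LE(S[0,k])$, and put $\eta=\gamma_\infty$. The vertices of $\gamma_k$ are ordered by the times of their last visits in $[0,k]$. A time $j\le k$ is one of these times exactly when $S(j,k]\cap\gamma_j=\varnothing$, and then $\gamma_j$ is an initial segment of $\gamma_k$. Let $\gamma_k(s,t]$ be the subpath of vertices whose last visit lies in $(s,t]$. Note that $\eta(0,t]\subset\gamma_k$ for $k\ge t$.

A time $v$ is a \emph{cut time} if $S[0,v]\cap S(v,\infty)=\varnothing$. If $v<v'$ are cut times, then $\gamma_k(v,v']=\LE(S[v+1,v'])$ for every $k\ge v'$.

\begin{lemma}[Cut times]\label{lem:cut}
We have $\Pp(k\text{ is a cut time})\gtrsim1/Q(k)$ for large $k$. For $t\ge0$ and $w\ge2$,
\[
\Pp\bigl([t,t+w]\text{ contains no cut time}\bigr)\lesssim\frac{\log(2+t/w)}{\log w}.
\]
In the high-dimensional case the numerator may be omitted.
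\end{lemma}
\begin{proof}
\emph{One cut time.} The probability $q(k)=\Ee\,e_{S[0,k]}(S_k)$ that $k$ is a cut time is nonincreasing, and $\sum_{k\le m}q(k)\ge\Ee\Cp(S[0,m])$. Taking $m=k^2$ in Lemma~\ref{lem:range} gives $q(k)\ge1/(2Q(k^2))-1/k$. This proves the first claim.

\emph{Long loops.} For $s\ge0$ and $u\ge2$,
\begin{equation}\label{eq:loops}
\Pp\bigl(S[0,s]\cap S[s+u,\infty)\ne\varnothing\bigr)\lesssim\frac{\log(2+s/u)}{\log u}.
\end{equation}
To see this, cover $[0,s]$ by intervals of lengths $2^ju$, $j\ge0$, the $j$th ending $2^ju$ steps before $s+u$. By \eqref{eq:late}, the $j$th contributes at most $h(2^ju)\,\Ee\Cp(S[0,2^ju])\lesssim1/\log u$. In the high-dimensional case these contributions sum to $O(u^{-1/2})$.

\emph{A recursion.} Say that $[s,s+3\ell]$ \emph{splits} if $S[s,v]\cap S(v,s+3\ell]=\varnothing$ for some $v\in[s+\ell,s+2\ell]$. Let $p(\ell)$ be the probability that it does not split. Such a $v$ is a cut time unless $S[0,s]$ meets $S[s+\ell,\infty)$ or $S[0,s+2\ell]$ meets $S[s+3\ell,\infty)$. The intervals $[6\ell,9\ell]$ and $[9\ell,12\ell]$ split independently, so \eqref{eq:loops} gives
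\begin{equation}\label{eq:square}
p(6\ell)\le p(\ell)^2+C/\log\ell.
\end{equation}

\emph{Starting the recursion.} Put $\pi(k)=\Pp(S[0,k]\cap S(k,2k]=\varnothing)\ge q(k)$, a nonincreasing sequence. Let $Z$ count the times $v$ that split $[0,3\ell]$. Then $\Ee Z\ge\ell\pi(2\ell)$. Two times $v,v'$ are both counted with probability at most $\pi(\lfloor|v-v'|/2\rfloor)^2$, by independence of non-overlapping intervals around them. Thus $\Ee Z^2\lesssim\ell\sum_{k\le\ell}\pi(k)^2$.

The sequence $(\ell+1)^{1/4}\pi(2\ell)$ tends to infinity, so there are arbitrarily large $\ell$ at which it exceeds all its earlier values. For these $\ell$ we have $\pi(k)\lesssim\pi(2\ell)(\ell/(k+1))^{1/4}$ when $k\le\ell$. Hence $\Ee Z^2\lesssim(\Ee Z)^2$, and $p(\ell)\le1-\delta$ for a fixed $\delta\in(0,1)$.

Choose such an $\ell_0$ with $C/\log\ell_0\le\delta(1-\delta)$. By \eqref{eq:square}, the numbers $x_j=p(6^j\ell_0)$ remain below $1-\delta$ and satisfy $x_{j+1}\le(1-\delta)x_j+C/\log(6^j\ell_0)$. So $p(\ell)\lesssim1/\log\ell$ for $\ell=6^j\ell_0$. Given large $w$, take such an $\ell$ with $3\ell\le w<18\ell$ and apply \eqref{eq:loops} to the interval $[t,t+3\ell]$.
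\end{proof}

\paragraph{Blocks.}
For a time interval $I=(s,s+b]$ write $R_I=S[s,s+b]$ and $\Gamma_I=\LE(S[s,s+b])$. Given $w<b/2$, call $I$ \emph{good} if $[s,s+w]$ and $[s+b-w,s+b]$ both contain cut times, and \emph{bad} otherwise.

\begin{lemma}[Blocks]\label{lem:block}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $k\ge s+b$, both $\gamma_k(I)$ and $\Gamma_I$ are subsets of $R_I$. If $I$ is good, they differ in size and in capacity by at most $2w+1$.
\item For disjoint intervals $I=(s,s+b]\subset[0,m]$ and any sets $A_I\subset R_I$,
\[
0\le\sum_I\Cp(A_I)-\Cp\Bigl(\bigcup_IA_I\Bigr)\le2\sum_I\chi(R_I,S[s+b,m]).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), both paths consist of the loop erasure between the two cut times and at most $2w+1$ further vertices. For (b), apply \eqref{eq:union} to each $A_I$ and the union of the later sets.
\end{proof}

\paragraph{Reversibility.}
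On paths of given length and endpoints there is a bijection that preserves the number of visits to each vertex and exchanges forward and backward loop erasure \cite[Lemma~7.2.1]{Law91}. Its construction works on any graph. We use two consequences.

First, a critical graph is amenable, hence unimodular \cite[Chapter~8]{LP}. The mass-transport principle then gives
\begin{equation}\label{eq:reverse}
\Ee F(\gamma_k,S_k)=\Ee F(\gamma_k,o)
\end{equation}
for every automorphism-invariant function $F\ge0$ of a finite set and a vertex.

Second, suppose that Wilson's algorithm has produced a subtree $\tr$ of $\cU$ containing the ray from $o$, which has the law of $\eta$. For $x\in\cU$ let $\zeta_x$ be the path in $\cU$ from $\tr$ to $x$. Reversing the walk from $x$ to $\tr$ gives, on any transient regular graph and for $F\ge0$,
\begin{equation}\label{eq:wilson}
\Ee\Bigl[\sum_{x\in\cU}F(\zeta_x)\Bigm|\tr\Bigr]=\sum_{z\in\tr}\sum_{j\ge0}\Ee_z\bigl[F(\LE(W[0,j]));\,j<\tau_\tr^+\bigr].
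\end{equation}
This is the occupation identity of \cite[Corollary~2.1]{Liu}. The terms with $j=0$ account for the vertices of $\tr$.

\subsection{The Brownian Kesten tree}\label{sec:kesten}

The tree $\cK$ consists of a half-line, the spine, with Brownian trees grafted on it according to a Poisson process of intensity $ds\,\mathbb N$. Here $\mathbb N$ is the excursion measure for the branching mechanism $q^2/2$. In the labelled version, labels evolve as $\xi$ along each geodesic from the root, independently after branch points \cite{DLG}.

Fix $T>0$. A \emph{continuum $k$-history} is a tree built from the spine by attaching $k$ segments in turn. For each segment we record the index of the earlier segment to which it is attached, the position of the attachment, its length, and its path of labels. We also record the labels of the spine on a bounded interval containing $[0,T]$. These records form a Polish space.

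The kernel $\sK$ adds one segment. It chooses a point $y$ of the tree by length measure and a length $t>0$ by Lebesgue measure, subject to $y$ being within distance $T-t$ of the root. It attaches a segment of length $t$ at $y$, labelled by a copy of $\xi$ started from the label of $y$. Let $\rho_k$ be the finite measure obtained by applying $\sK$ a total of $k$ times to the spine. We use two known facts.

\begin{enumerate}[label=(K\arabic*)]
\item Record the distances and labels of the root and of the $k$ endpoints. The image of $\rho_k$ is then the expected $k$-point measure of the root ball of radius $T$ in $\cK$. Its mass is at most $k!(T^2/2)^k$ \cite[Corollary~2.9]{Liu}.
\item Suppose that all expected $k$-point measures of a sequence of random rooted spaces converge weakly to those of a space whose total mass has $k$th moment at most $k!C^k$. Then the spaces converge in law in the rooted Gromov-weak topology. This is \cite[Theorem~4.2]{FR}, in the rooted form of \cite[Lemma~2.10]{Liu}, and it holds for labels in any Polish space.
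\end{enumerate}
In (K1) the labels are added along the segments after the tree has been sampled, so the choice of spatial motion plays no role.

\section{Length and capacity of loop-erased random walk}\label{sec:lerw}

Put $a(N)=N^{-1}\Ee|\gamma_N|$ and $c(N)=N^{-1}\Ee\Cp(\gamma_N)$. We first find the asymptotics of these means. We then prove a law of large numbers in the uniform form needed in Section~\ref{sec:campbell}.

\begin{proposition}[Means]\label{prop:means}
There are $\alpha,\beta\in(0,\infty)$ such that $a(N)\sim a_N:=\alpha Q(N)^{-1/3}$ and $c(N)\sim c_N:=\beta/Q(N)$. In the critical case $\beta=1/3$ and $\Ee\,e_{\gamma_N}(o)\sim a_N$.
\end{proposition}

\begin{proposition}[Uniform law of large numbers]\label{prop:lln}
Fix $M<\infty$ and put $r=\lfloor N/\Lambda^2\rfloor$. There is a sequence $\varepsilon_N\to0$ such that, conditionally on any value of $S[0,r]$, the following holds with probability at least $1-\varepsilon_N$. For all $k\le\infty$ and $0\le s\le t\le k\wedge MN$, the path $\sigma=\gamma_k(s,t]$ satisfies
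\[
\bigl||\sigma|-a_N(t-s)\bigr|\le\varepsilon_Na_NN,
\]
and both $\Cp(\sigma)$ and $\Cp_r(\sigma)$ lie within $\varepsilon_Nc_NN$ of $c_N(t-s)$.
\end{proposition}

Together these propositions imply Theorem~\ref{thm:lerw}. In Sections~\ref{sec:escape}--\ref{sec:rec} we assume that $X$ is critical.

\subsection{Escape probabilities}\label{sec:escape}

Let $A_m=\{o\}\cup\eta(0,m]$. Let $E^1_m$ be the event that $W^1[1,\infty)$ avoids $A_m$. Let $E_m^3$ be the event that $W^1[1,\infty)$ and $W^2[1,\infty)$ avoid $A_m$, and $W^3[1,\infty)$ avoids $A_m\setminus\{o\}$. For $J\in\{1,3\}$, the probability $f_J(m)=\Pp(E_m^J)$ is nonincreasing in $m$. We drop $J$ when its value does not matter.

Since $A_m\subset\gamma_m$, equation \eqref{eq:reverse} and Lemma~\ref{lem:cut} give $f_1(m)\gtrsim1/\log m$. Jensen's inequality gives $f_3\ge f_1^3$. Thus
\begin{equation}\label{eq:apriori}
f(m)\gtrsim(\log m)^{-3},
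\end{equation}
and negligible errors are small even relative to $f(m)$.

Define $\widehat E_m$ like $E_m$, but with all walks stopped at time $m\Lambda(m)$. The two events agree unless some walk visits $S[0,m]$ after that time. By \eqref{eq:late}, $\Pp(E_m\triangle\widehat E_m)$ is negligible.

We shall work along a sequence of powers of two,
\[
m_{i+1}=2^{\lceil\sqrt{\log m_i}\rceil}m_i,\qquad m_0=4,\qquad\text{for which }\log m_i\asymp i^2.
\]
Let $B(m,m')$ be the event that one of $W^1,W^2,W^3$ meets $S(m,m']$. Note that $E_m\setminus E_{m'}\subset B(m,m')$.

\begin{lemma}[Slow variation]\label{lem:slow}
For large $m$ and all $m'\ge m$,
\[
0\le f(m)-f(m')\le\Pp\bigl(E_m\cap B(m,m')\bigr)\lesssim f(m)\frac{\log(2m'/m)}{\log m}.
\]
\end{lemma}
\begin{proof}
Put $\Lambda=\Lambda(m)$, $m^-=\lfloor m/\Lambda^2\rfloor$ and $t=\lfloor m/\Lambda\rfloor$. Then $E_m\subset E_{m^-}$ and $\widehat E_{m^-}\in\cF_t$. Condition on $\cF_t$. By \eqref{eq:late}, $S[m,\infty)$ meets $W^i[0,t]$ with negligible probability. Lemma~\ref{lem:inter} bounds the probability that $S(m,m']$ meets $W^i[t,\infty)$. Using \eqref{eq:apriori} to absorb the negligible terms, we get
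\begin{equation}\label{eq:shift}
\Pp\bigl(E_m\cap B(m,m')\bigr)\lesssim f(m^-)\frac{\log(2m'/m)}{\log m}.
\end{equation}
It remains to show that $f(m^-)\lesssim f(m)$.

For large $i$ and $m\ge m_i$ we have $m^-\ge m_{i-1}$. So \eqref{eq:shift} gives $f(m_{i+1})\ge f(m_i)-Cf(m_{i-1})/i$. By \eqref{eq:apriori}, the inequality $f(m_{i-1})\le2f(m_i)$ holds for infinitely many $i$. Once it holds for a large $i\ge4C$, it holds for $i+1$, and hence for all later indices. For $m\in[m_i,m_{i+1}]$ we conclude that $f(m^-)\le f(m_{i-1})\le4f(m_{i+1})\le4f(m)$.
\end{proof}

\begin{lemma}[Length and capacity as escape probabilities]\label{lem:ident}
Both $a(N)$ and $\Ee\,e_{\gamma_N}(o)$ equal $f_1(N)(1+O(\varpi))$, and $c(N)=f_3(N)(1+O(\varpi))$.
\end{lemma}
\begin{proof}
Add the vertices of $\gamma_N$ in the order of their last visits. By \eqref{eq:increment},
\begin{align*}
\Ee|\gamma_N|&=\sum_{k=0}^N\Pp\bigl(S(k,N]\cap\gamma_k=\varnothing\bigr),\\
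\Ee\Cp(\gamma_N)&=\sum_{k=0}^N\Ee\bigl[e_{\gamma_k}(S_k)\,\Pp_{S_k}(\tau_{\gamma_k\setminus\{S_k\}}=\infty);\ S(k,N]\cap\gamma_k=\varnothing\bigr].
\end{align*}
Apply the Markov property at time $k$ and then \eqref{eq:reverse}. The $k$th term becomes the probability of an event defined like $E^1_m$, respectively $E^3_m$, but with $\gamma_k$ in place of $A_m$ and with $W^1$ stopped at time $N-k$.

Take $m=\lfloor N/\Lambda^2\rfloor$ and $N/\Lambda\le k\le N-N/\Lambda$. Outside a negligible event, neither $S$ nor $W^1$ visits $S[0,m]$ after time $N/\Lambda$. In that case
\[
A_m\subset\gamma_k\subset A_m\cup S(m,N],
\]
and the $k$th event lies between $E_m\setminus B(m,N)$ and $E_m$. By Lemma~\ref{lem:slow}, its probability is $f(N)(1+O(\varpi))$. The other values of $k$ form a negligible fraction of the total. The same inclusions with $k=N$ give the claim for $\Ee\,e_{\gamma_N}(o)$.
\end{proof}

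Lemma~\ref{lem:range} gives $c(u)\lesssim1/\log u$. Combining this with the last two lemmas, we obtain, for large $u$ and $u'\ge u$,
\begin{equation}\label{eq:cslow}
|c(u')-c(u)|\lesssim\frac1{\log u}\Bigl((\log u)^{-9/10}+\frac{\log(u'/u)}{\log u}\Bigr).
\end{equation}

\subsection{Hitting a range of scales}

The next lemma supplies the coefficient in the recursion. It is also the main input for Theorem~\ref{thm:kingman}.

\begin{lemma}[Hitting probability]\label{lem:hit}
Let $m<m'$ be large powers of two, and take $L,\varpi,\Lambda$ at scale $m$. Assume that $\theta:=\log(m'/m)/L$ lies in $[\varpi,1]$. Let $S$ and $W$ start at $x$ and $y$, where $d(x,y)^2\le m/\Lambda$. Put
\[
H=\Pp\bigl(W\text{ meets }\eta(m,m']\bigm|S\bigr),\qquad \overline H=\Pp\bigl(W\text{ meets }S(m,m']\bigm|S\bigr).
\]
Then $\|\overline H\|_{3/2}\lesssim\theta$ and
\[
\Ee H=c(m)\bigl(Q(m')-Q(m)\bigr)+O(\theta^{4/3}).
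\]
\end{lemma}
\begin{proof}
For each power of two $k\in[m,m')$, divide $(k,2k]$ into $\Lambda$ blocks $I=(s,s+b]$ of length $b=k/\Lambda$, and put $w=b/\Lambda$. There are $O(\theta L)$ values of $k$. With $A=\eta(m,m']$, the last-exit decomposition gives
\begin{equation}\label{eq:lastexit}
H=\sum_I\sum_{z\in\eta(I)}G(y,z)e_A(z),\qquad \overline H\le\sum_I\sum_{z\in R_I}G(y,z)e_{R_I}(z).
\end{equation}

\emph{Freezing the Green function.} Let $I\subset(k,2k]$ and $s\le t\le s+b$. The bound $p_t\lesssim k^{-2}$, the volume growth and \eqref{eq:green} give $\|G(y',S_t)\|_{7/4}\lesssim1/k$ for every vertex $y'$. By the same heat-kernel bound and \eqref{eq:diff}, outside an event of probability $O(\Lambda^{-1/2})$,
\[
d(y,S_s)\ge\sqrt k\,\Lambda^{-1/8},\qquad d(S_s,S_t)\le\sqrt k\,\Lambda^{-1/4}.
\]
Use the continuity estimate in \eqref{eq:green} when these inequalities hold, and H\"older's inequality when they fail. It follows that
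\[
k\,\|G(y,S_t)-G(y,S_s)\|_{3/2}\quad\text{and}\quad k\,\|G(y,S_s)-G(x,S_s)\|_{3/2}
\]
are negligible. Escape probabilities are at most one. We may therefore replace $G(y,z)$ by $G(y,S_s)$ in \eqref{eq:lastexit}, at a cost negligible in $L^{3/2}$.

The variable $\Cp(R_I)$ is independent of $S_s$, and its $L^{3/2}$ norm is $O(b/L)$ by \eqref{eq:rangeB}. Each $k$ thus contributes $O(1/L)$ to $\|\overline H\|_{3/2}$. This proves the first claim.

\emph{The main term.} We must estimate $\sum_I\Ee[G(y,S_s)\,e_A(\eta(I))]$. Replace $e_A(\eta(I))$ by $\Cp(\Gamma_I)$, which is independent of $S_s$ and has mean $b\,c(b)$. Since $\Ee G(x,S_s)=g(s)$ and $g$ is monotone, the blocks in $(k,2k]$ contribute $c(b)(Q(2k)-Q(k))$, up to a negligible error. By \eqref{eq:cslow}, $c(b)=c(m)+O(\theta/L)$. The sum over $k$ is therefore $c(m)(Q(m')-Q(m))+O(\theta^2)$.

\emph{The error in mean.} Put $D_I=|\Cp(\Gamma_I)-e_A(\eta(I))|$, so that $D_I\le\Cp(R_I)$. We claim that
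\begin{equation}\label{eq:deficit}
\sum_{I\subset(k,2k]}\Ee D_I\lesssim\theta k/L.
\end{equation}
Since $e_A(\eta(I))\le\Cp(\eta(I))$, the sum of the $D_I$ is at most
\[
\sum_I\bigl|\Cp(\Gamma_I)-\Cp(\eta(I))\bigr|+\Bigl[\sum_I\Cp(\eta(I))-\Cp(\eta(k,2k])\Bigr]+\Bigl[\Cp(\eta(k,2k])-e_A(\eta(k,2k])\Bigr].
\]
Each block is bad with probability $O(\varpi)$ by Lemma~\ref{lem:cut}. So the first term has mean $O(\varpi k/L)$ by Lemma~\ref{lem:block}(a) and \eqref{eq:rangeB}. The second has mean $O(\varpi k/L)$ by Lemma~\ref{lem:block}(b) and \eqref{eq:cross}, applied at the end of each block with cutoff $w$. By \eqref{eq:screen}, the third is at most
\[
\chi(S[0,k],S[k,2k])+\chi(S[k,2k],S[2k,m']).
\]
Its mean is $O((\varpi+\theta)k/L)$ by \eqref{eq:cross} with cutoff $b$. This proves \eqref{eq:deficit}.

\emph{The weighted error.} Lemma~\ref{lem:range} gives $\Ee D_I^3\lesssim(b/L)^2\,\Ee D_I+b^{8/3}$. By H\"older's inequality, concavity of the cube root and \eqref{eq:deficit},
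\[
\sum_{I\subset(k,2k]}\Ee[G(y,S_s)D_I]\lesssim\frac1k\sum_{I\subset(k,2k]}\|D_I\|_3\lesssim\frac{\Lambda}{k}\Bigl(\theta\frac{b^3}{L^3}+b^{8/3}\Bigr)^{1/3}\lesssim\frac{\theta^{1/3}}L.
\]
Summing over $k$ gives $O(\theta^{4/3})$.
\end{proof}

\subsection{The recursion}\label{sec:rec}

\begin{lemma}[One step]\label{lem:rec}
For $J\in\{1,3\}$,
\[
\frac{f_J(m_{i+1})}{f_J(m_i)}=1-J\,c(m_i)\bigl(Q(m_{i+1})-Q(m_i)\bigr)+O(i^{-4/3}).
\]
\end{lemma}
\begin{proof}
Write $m=m_i$ and $m'=m_{i+1}$, and take $L,\varpi,\Lambda$ at scale $m$. Put $t=m\Lambda$ and $u=m\Lambda^4$. Let $S'=S(t+\cdot)$ and $\eta'=\LE(S')$.

Condition on $\cF_t$. By Lemma~\ref{lem:cut} and \eqref{eq:late}, the following holds outside an event of conditional probability $O(\varpi)$. The walk $S'$ has a cut time in $[u/2,u]$, and $S'[u/2,\infty)$ avoids the first $t$ steps of $S,W^1,W^2,W^3$. Then $\eta(t+u,t+m']=\eta'(u,m']$, and the walks $W^j$ can meet this set only after time $t$.

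By Lemma~\ref{lem:slow}, the event $E_m\cap B(m,t+u)$ has probability $O(\varpi f(m))$. Replace $E_m$ by $\widehat E_m\in\cF_t$. We obtain
\[
f_J(t+m')=\Ee\Bigl[\mathbf 1_{\widehat E_m}\,\Ee\Bigl[\prod_{j\le J}(1-H_j)\Bigm|\cF_t\Bigr]\Bigr]+O(\varpi f_J(m)),
\]
where $H_j$ is the conditional probability, given $\cF_t$ and $S'$, that $W^j[t,\infty)$ meets $\eta'(u,m']$.

By \eqref{eq:diff}, we have $d(S_t,W^j_t)^2\le u/\Lambda(u)$ outside a negligible event. Lemma~\ref{lem:hit} then applies to the pair $(u,m')$, with $\theta\asymp L^{-1/2}$. Expand the product to first order and use $H_j^2\le H_j^{3/2}$. The inner expectation equals
\[
1-J\,c(u)\bigl(Q(m')-Q(u)\bigr)+O(L^{-2/3}).
\]
By \eqref{eq:h} and \eqref{eq:cslow}, replacing $u$ by $m$ costs $O(\varpi)$. Finally, $f_J(t+m')=f_J(m')(1+O(1/L))$ by Lemma~\ref{lem:slow}, and $L\asymp i^2$.
\end{proof}

\subsection{Proofs of the propositions}

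\begin{proof}[Proof of Proposition~\ref{prop:means}]
\emph{The critical case.} Put $\Delta_i=Q(m_{i+1})-Q(m_i)$, so that $c(m_i)\Delta_i=O(1/i)$. By Lemma~\ref{lem:rec}, consecutive terms of the sequence $f_1(m_i)^3/f_3(m_i)$ have ratio $1+O(i^{-4/3})$. The sequence therefore converges to a limit in $(0,\infty)$.

Let $Z_i=1/f_3(m_i)$. Lemmas~\ref{lem:ident} and~\ref{lem:rec} give
\[
Z_{i+1}=(1+\epsilon_i)Z_i+3\Delta_i,\qquad\epsilon_i=O(i^{-4/3}).
\]
Divide by the partial products of the factors $1+\epsilon_i$, starting from a large index. These products converge to a positive limit, and $\sum_i\Delta_i=\infty$. Hence $Z_i\sim3Q(m_i)$. On $[m_i,m_{i+1}]$, the functions $f_1$, $f_3$ and $Q$ vary by factors $1+O(1/i)$. So $f_3\sim1/(3Q)$ and $f_1\sim\alpha Q^{-1/3}$ for some $\alpha\in(0,\infty)$. Lemma~\ref{lem:ident} completes this case.

\emph{The high-dimensional case.} We must show that $a(N)$ and $c(N)$ have positive limits. Fix a large $b$, and divide time into blocks of length $b$, with $w=\lfloor\sqrt b\rfloor$. By Lemma~\ref{lem:cut}, every block is bad with probability $O(1/\log b)$, wherever it lies. Lemma~\ref{lem:block}(a) gives $\limsup_Na(N)\le a(b)+O(1/\log b)$. Hence $a(N)$ converges. By subadditivity of capacity, the same argument applies to $c(N)$.

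By Lemma~\ref{lem:cut}, every time is a cut time with probability at least some $q_*>0$. The points $S_k$ with $k\le N$ a cut time are distinct vertices of $\gamma_N$, so $a(N)\ge q_*$. Apply \eqref{eq:var} to $\lambda$ times the counting measure on these points. This gives $\lim_Nc(N)\ge2\lambda q_*-2\lambda^2Q(\infty)$, which is positive for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lln}]
All estimates below are conditional on $S[0,r]$ and uniform in its value. Divide $(0,MN]$ into blocks of length $b=\lfloor N/\Lambda^3\rfloor$, and put $w=\lfloor b/\Lambda\rfloor$. Keep only the blocks that start after time $2N/\Lambda$. The discarded blocks, and any two partial blocks, cover $O(N/\Lambda)$ times. This is negligible compared with $a_NN$ and $c_NN$.

By \eqref{eq:late}, the walk visits $S[0,r]$ after time $2N/\Lambda$ with negligible probability. If it does not, then every cut time of $S[r,\infty)$ after $2N/\Lambda$ is a cut time of $S$. By Lemma~\ref{lem:cut}, each remaining block is bad with probability $O(\varpi)$. The bad blocks therefore have total duration with mean $O(\varpi N)=o(a_NN)$. By \eqref{eq:rangeB}, the sum of $\Cp(R_I)$ over them has mean $O(\varpi N/Q(N))=o(c_NN)$.

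The pairs $(|\Gamma_I|,\Cp(\Gamma_I))$ are independent and identically distributed, with entries at most $b+1$. Their means are $b\,a(b)\sim b\,a_N$ and $b\,c(b)\sim b\,c_N$. By Kolmogorov's maximal inequality, their centred partial sums are uniformly $O(N\Lambda^{-3/2})$ in probability. Now apply Lemma~\ref{lem:block}(a). With probability $1-o(1)$, uniformly in $k,s,t$,
\[
\sum_{I\subset(s,t]}|\gamma_k(I)|=a_N(t-s)+o(a_NN),\qquad\sum_{I\subset(s,t]}\Cp(\gamma_k(I))=c_N(t-s)+o(c_NN).
\]
The first relation is the claim for $|\sigma|$. The second gives the upper bound on $\Cp_r(\sigma)$, by subadditivity and \eqref{eq:capr}, because $b\,h(r)$ is negligible. It also gives the lower bound on $\Cp(\sigma)$. Indeed, the error in Lemma~\ref{lem:block}(b), summed over all blocks, has mean $O(\varpi N/Q(N))$ by \eqref{eq:cross} with cutoff $w$. Since $\Cp\le\Cp_r$, the proof is complete.
\end{proof}

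\section{Convergence of the Campbell measures}\label{sec:campbell}

Fix $T>0$. Put $N=N_n$, $r=\lfloor N/\Lambda^2\rfloor$ and $\kappa=c_N/a_N$. Then
\[
a_NN\sim n,\qquad v_n\sim\kappa nN,\qquad\kappa n\gtrsim N/L.
\]
We prove Theorems~\ref{thm:main} and~\ref{thm:labels} together. For the former, ignore every mention of labels. For the latter, give $E$ a Carnot--Carath\'eodory metric and interpolate labels along geodesics. Labels of vertices $x$ and $y$ are then within distance $O(d(x,y)/\sqrt N)$.

\paragraph{Histories.}
Let $M\in[T,\infty]$. A \emph{$k$-history} is a sequence $\mathsf H=(\zeta^0,\ldots,\zeta^k)$ of self-avoiding paths. The path $\zeta^0$ starts at $o$ and has $\lfloor Mn\rfloor$ steps. For $i\ge1$, the path $\zeta^i$ starts on the tree formed by the earlier paths, has no other vertex on it, and ends at a vertex $x_i$ within tree distance $Tn$ of $o$. Let $\tr$ be the tree formed by all the paths. Dividing lengths by $n$ and applying $\phi_n$ turns $\mathsf H$ into a continuum history.

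The kernel $\sK_n$ appends a path to $\mathsf H$ according to the measure
\begin{equation}\label{eq:kernel}
\frac1{v_n}\sum_{z\in\tr}\sum_{j\ge0}\Pp_z\Bigl(j<\tau_\tr^+,\ d_\tr(o,z)+|\LE(W[0,j])|-1\le Tn,\ \LE(W[0,j])\in\cdot\Bigr).
\end{equation}

Call a vertex $x$ of a tree \emph{light} if the tree path $\sigma$ from $o$ to $x$ satisfies $\Cp_r(\sigma)\le(T+1)\kappa n$. Let $\Omega$ be the event that the vertex of $\eta$ at distance $\lfloor Tn\rfloor$ along $\eta$ is light. Let $\rho_0^{n,M}$ be the law of the first $\lfloor Mn\rfloor$ steps of $\eta$, restricted to $\Omega$. To obtain $\rho_{k+1}^{n,M}$, apply $\sK_n$ to $\rho_k^{n,M}$ and keep only the histories in which $x_{k+1}$ is light.

Take $\eta$ to be the ray from $o$ in $\cU$. On $\Omega$, let $\widetilde\mu_n$ give mass $1/v_n$ to each light vertex of $B_\cU(o,Tn)$. Off $\Omega$, put $\widetilde\mu_n=0$. Whether a vertex is light is known once its path to $o$ has been exposed. By \eqref{eq:wilson}, $\rho_k^{n,\infty}$ is therefore the expected measure of the histories of $k$ vertices sampled from $\widetilde\mu_n$, which is the $k$th Campbell measure of $\widetilde\mu_n$.

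\begin{proposition}[Convergence of moments]\label{prop:moments}
For every $k\ge1$, the expected $k$-point measure of $(B_\cU(o,Tn),n^{-1}d_\cU,\widetilde\mu_n)$ converges weakly to that of the root ball of radius $T$ in $\cK$. Moreover, $v_n^{-1}|B_\cU(o,Tn)|-\widetilde\mu_n(\cU)\to0$ in probability.
\end{proposition}

\subsection{Long walks and total mass}

\begin{lemma}[Long walks]\label{lem:long}
Uniformly in the value of $S[0,r]$,
\[
\Ee\bigl[\#\{j>(T+1)N:|\gamma_j|\le Tn+1\}\bigm|S[0,r]\bigr]=o(N).
\]
\end{lemma}
\begin{proof}
Let $t_1$ be the first time counted. Let $t_{i+1}$ be the first time counted that is at least $t_i+(T+3)N$. By Proposition~\ref{prop:lln}, $|\eta(0,(T+1)N]|>Tn+1$ with conditional probability $1-o(1)$. Hence $t_1<\infty$ has conditional probability $o(1)$.

On $\{t_i<\infty\}$, let $S'$ be the walk after time $t_i$, with loop erasure $\eta'$. The later loop erasures of $S$ are those of $\gamma_{t_i}$ followed by $S'$. With conditional probability $1-o(1)$, three things happen:
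\begin{itemize}
\item $S'[N,\infty)$ avoids $\gamma_{t_i}$, by \eqref{eq:late} and because $n\,h(N)\to0$;
\item $S'$ has a cut time in $[N,2N]$;
\item $|\eta'(2N,(T+3)N]|>Tn+1$.
\end{itemize}
The last set is then contained in $\gamma_j$ for all $j\ge t_i+(T+3)N$, so $t_{i+1}=\infty$. Thus the expected number of finite $t_i$ is $o(1)$, and each accounts for $O(N)$ times.
\end{proof}

For a history $\mathsf H$ and $z\in\tr$, put $p_z=\Pp_z(\tau_\tr^+>r)$. By Lemma~\ref{lem:long}, the vertex $z$ contributes at most $(r+CNp_z)/v_n$ to \eqref{eq:kernel}. Only vertices within tree distance $Tn$ of $o$ contribute. If $\mathsf H$ is in the support of $\rho_k^{n,M}$, these lie on $k+1$ paths from $o$ to light vertices, so their values $p_z$ sum to at most $(k+1)(T+1)\kappa n$. Consequently, for fixed $k$ and uniformly in $n$, $M$ and such $\mathsf H$,
\begin{equation}\label{eq:mass}
\sK_n(\mathsf H,\cdot)\text{ has mass }O(1),\quad\text{and the terms with }j>(T+1)N\text{ have mass }o(1).
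\end{equation}

\subsection{One insertion}

Let $M<\infty$ and $\varepsilon_n\to0$. Call a history \emph{regular} for $(\varepsilon_n)$ if every subpath $\sigma$ of each $\zeta^i$ satisfies the first inequality below, and the tree satisfies the second:
\begin{equation}\label{eq:regular}
\Cp_r(\sigma)\le\kappa(|\sigma|+\varepsilon_nn),\qquad\Cp(\tr)\ge\kappa(|\tr|-\varepsilon_nn).
\end{equation}

\begin{lemma}[Insertion into a regular history]\label{lem:insert}
Fix $k$, $M<\infty$ and $\varepsilon_n\to0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a sequence $\varepsilon'_n\to0$ with the following property. Uniformly over regular $k$-histories $\mathsf H$, all but $o(1)$ of the mass of $\sK_n(\mathsf H,\cdot)$ is carried by histories that are regular for $(\varepsilon_n')$ and in which $x_{k+1}$ is light.
\item If regular histories $\mathsf H_n$ converge after rescaling to $\mathsf H_\infty$, then the rescaled measures $\sK_n(\mathsf H_n,\cdot)$ converge weakly to $\sK(\mathsf H_\infty,\cdot)$.
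\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Attachment points.} Partition $\tr$ into $\zeta^0$ and the paths $\zeta^i$ with their first vertices removed. Let $\sigma$ be a subpath of one of these pieces. Then
\[
\sum_{z\in\sigma}p_z\le\Cp_r(\sigma)\le\kappa|\sigma|+o(\kappa n).
\]
The set $\tr\setminus\sigma$ is a disjoint union of at most $k+2$ such subpaths, so it obeys the same upper bound. On the other hand, $\sum_{z\in\tr}p_z\ge\sum_{z\in\tr}e_\tr(z)\ge\kappa|\tr|-o(\kappa n)$. All these bounds must therefore be sharp:
\begin{equation}\label{eq:even}
\sum_{z\in\sigma}p_z=\kappa|\sigma|+o(\kappa n),\qquad\sum_{z\in\tr}\bigl(p_z-e_\tr(z)\bigr)=o(\kappa n).
\end{equation}

\emph{Shortening the avoidance.} In \eqref{eq:kernel}, the terms with $j<r$ have mass at most $r|\tr|/v_n=o(1)$. The terms with $j>(T+1)N$ have mass $o(1)$ by Lemma~\ref{lem:long} and \eqref{eq:even}. In the remaining terms, replace the event $\{j<\tau_\tr^+\}$ by $\{r<\tau_\tr^+\}$. By \eqref{eq:even}, this adds mass at most
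\[
\frac{(T+1)N}{v_n}\sum_{z\in\tr}\bigl(p_z-e_\tr(z)\bigr)=o(1).
\]
The new event is determined by $W[0,r]$. It is therefore enough to prove estimates that hold conditionally on $W[0,r]$, uniformly in its value.

\emph{The new branch.} Put $\zeta=\LE(W[0,j])$. By Proposition~\ref{prop:lln}, with conditional probability $1-o(1)$, the following holds for all $j\le(T+1)N$:
\begin{itemize}
\item $|\zeta|/n=j/N+o(1)$, and the $i$th vertex of $\zeta$ is last visited at time $(i/n+o(1))N$, uniformly in $i$;
\item every subpath $\sigma$ of $\zeta$ satisfies $\Cp_r(\sigma)\le\kappa|\sigma|+o(\kappa n)$;
\item $\Cp(\zeta)\ge\kappa|\zeta|-o(\kappa n)$.
\end{itemize}
Apply \eqref{eq:cross} to the walk after time $r$, with cutoff $N/\Lambda$. Since $\Cp(\tr)\lesssim\kappa n$, we get
\[
\Ee\bigl[\chi(\tr,W[0,(T+1)N])\bigm|W[0,r]\bigr]\lesssim N/\Lambda+\varpi\kappa n=o(\kappa n).
\]
By \eqref{eq:union}, $\Cp(\tr\cup\zeta)\ge\kappa|\tr\cup\zeta|-o(\kappa n)$ with conditional probability $1-o(1)$. So the enlarged history is regular for a suitable sequence $(\varepsilon_n')$. The path from $o$ to $x_{k+1}$ is a union of at most $k+2$ subpaths of the $\zeta^i$, of total size at most $Tn+O(k)$. Hence $x_{k+1}$ is light for large $n$. This proves (a).

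\emph{Labels.} In the setting of Theorem~\ref{thm:labels}, \eqref{eq:diff} shows that $W[0,r]$ leaves the ball $B(z,\sqrt{r\Lambda})$ with probability $O(1/\Lambda)$. Such walks contribute mass $O(|\tr|N/(v_n\Lambda))=o(1)$. For all other walks, the labels move by $o(1)$ during the first $r$ steps. After time $r$ the walk is unconditioned, so its labels converge to $\xi$ started from the label of $z$. This convergence is uniform in $z$ by left-invariance. By the first item above, the labels of $\zeta$ converge to the same process, run for time $j/N$.

\emph{The limit.} The pair $(z,j)$ has weight $p_z/v_n\sim(p_z/\kappa n)\cdot N^{-1}$. By \eqref{eq:even}, the first factor converges to length measure on the tree. The second converges to Lebesgue measure for $t=j/N\in[0,T+1]$. The restriction to the ball becomes the condition that $z$ lie within distance $T-t$ of the root. The boundary of this condition has measure zero, and (b) follows.
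\end{proof}

\subsection{The infinite spine and proof of the main theorem}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
\emph{A finite spine.} Fix $M<\infty$. We claim that, for each $k$, the rescaled measure $\rho_k^{n,M}$ converges weakly to $\rho_k$, and that it gives mass $o(1)$ to irregular histories for some sequence $\varepsilon_n\to0$.

For $k=0$ this follows from Proposition~\ref{prop:lln} applied to $\eta$, together with the invariance principle for the labels. The same proposition gives $\Pp(\Omega)\to1$.

Assume the claim for $k$. Restrict to regular histories and normalize the measures. By Skorokhod's theorem we can realize the histories on one probability space so that their rescalings converge almost surely. Lemma~\ref{lem:insert}, the bound \eqref{eq:mass} and dominated convergence then give the claim for $k+1$.

\emph{The tail of the spine.} Keep track of the walks $W^i[0,j_i]$ that generate the branches. The measures $\rho_k^{n,M}$ then live on a common space, and they differ only in how much of $\eta$ the walks must avoid. Thus
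\[
\rho_k^{n,\infty}\le\rho_k^{n,M}\le\rho_k^{n,T}.
\]
The mass of $\rho_k^{n,M}-\rho_k^{n,\infty}$ is at most the $\rho_k^{n,T}$-mass of the event that some $W^i[0,j_i]$ meets $\eta$ beyond its first $\lfloor Mn\rfloor$ steps. By \eqref{eq:mass}, we may assume that all $j_i\le(T+1)N$.

Let $M>T+3$ and $t_0=\lceil(T+1)N\rceil$. By Proposition~\ref{prop:lln}, with probability $1-o(1)$, the first $\lfloor Tn\rfloor$ steps of $\eta$ are those of $\gamma_{t_0}$, and the part of $\eta$ beyond $\lfloor Mn\rfloor$ steps lies in $S[(M-1)N,\infty)$. By \eqref{eq:mass}, the exceptional spines contribute $o(1)$.

For the other spines, the measure of the walks $W^i$ is the one built from the first $\lfloor Tn\rfloor$ steps of $\gamma_{t_0}$. This measure depends only on $S[0,t_0]$ and has mass $O(1)$. The walks visit $O(N)$ vertices in total. Conditioning on $S[0,t_0]$ and using \eqref{eq:late}, we bound the mass of $\rho_k^{n,M}-\rho_k^{n,\infty}$ by
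\[
o(1)+CN\,h\bigl((M-T-3)N\bigr)\le o(1)+\frac{C}{M-T-3},
\]
where $C$ does not depend on $M$. The distances and labels of $o,x_1,\ldots,x_k$ are continuous functions of the rescaled history. Letting $n\to\infty$ and then $M\to\infty$, and using (K1), proves the first assertion.

\emph{The removed mass.} By \eqref{eq:wilson}, the expected mass of the vertices of the ball that are not light, on $\Omega$, is at most
\[
\int\sK_n(\mathsf H,\{x_1\text{ is not light}\})\,\rho_0^{n,T}(d\mathsf H).
\]
This tends to zero by Lemma~\ref{lem:insert}(a) and \eqref{eq:mass}. Since $\Pp(\Omega)\to1$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:labels}]
By Proposition~\ref{prop:moments}, (K1) and (K2), the rescaled ball with measure $\widetilde\mu_n$ converges in law to the root ball of radius $T$ in $\cK$. Restoring the removed vertices adds a mass that tends to zero in probability. The $k$-point measures therefore change by $o(1)$ in total variation, in probability, and the limit is unchanged. This holds for every $T>0$.
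\end{proof}

\section{Merging of distant rays}\label{sec:kingman}

\begin{proof}[Proof of Theorem~\ref{thm:kingman}]
Let $S^1,\ldots,S^k$ be independent walks from $x_1^n,\ldots,x_k^n$, with loop erasures $\eta^1,\ldots,\eta^k$. Put $\Theta(m)=\frac13\log(Q(m)/Q(n))$.

Fix $K\ge1$ and $\varepsilon\in(0,1/2)$, and put $\ell=\lceil K/\varepsilon\rceil$. In this proof, $m_j$ denotes the least power of two exceeding $n^{1+j\varepsilon}$, and $\Lambda_j=\Lambda(m_j)$. For $1\le j<\ell$, call $[m_j,m_{j+1}]$ the $j$th \emph{epoch}. Implicit constants do not depend on $K$ or $\varepsilon$, and $o(1)$ refers to $n\to\infty$. By \eqref{eq:h}, both $\Theta(m_1)$ and $\Theta(m_{j+1})-\Theta(m_j)$ are $O(\varepsilon)+o(1)$. Also $\Theta(m_\ell)\ge\frac13\log K-O(1)$.

\emph{Step 1: separating the epochs.} By \eqref{eq:diff}, the set $S^i[0,m_{-1}]$ lies within distance $n^{1/2-\varepsilon/4}$ of $x_i^n$ with probability $1-o(1)$. By \eqref{eq:green}, another walk then meets it with probability at most $n^{-\varepsilon+o(1)}$. Apply Lemma~\ref{lem:inter} to $S^i[m_{-1},m_1]$. With probability $1-O(\varepsilon)-o(1)$, no $S^i[0,m_1]$ meets another walk.

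Let $\mathcal S$ be the event that the following hold for all $1\le j\le\ell$ and $i\ne i'$:
\begin{enumerate}[label=(\roman*)]
\item $S^i$ has cut times in $[m_j/2,m_j]$ and in $[m_j,2m_j]$;
\item $S^i[0,2m_j\Lambda_j^3]\cap S^{i'}[m_j/2,\infty)=\varnothing$;
\item $|\eta^i(m_j/2,m_j]|\ge m_j/\log m_j$.
\end{enumerate}
Then $\Pp(\mathcal S)\to1$. For (i) use Lemma~\ref{lem:cut}, and for (iii) use Proposition~\ref{prop:lln}. For (ii), split $S^i$ at time $m_j/\Lambda_j$ and apply \eqref{eq:late} to the first part and Lemma~\ref{lem:inter} to the second.

Call $[m_j/2,2m_j\Lambda_j^3]$ a \emph{window}. On $\mathcal S$, the two times of an intersection between different walks lie outside all windows and on the same side of each. Moreover, between windows $j$ and $j+1$, the loop erasure of $S^i[s,t]$ is the same for all $s\le m_j$ and $t\ge m_{j+1}$.

\emph{Step 2: one epoch.} For $i<i'$, let $F_j(i,i')$ be the event that $S^{i'}[m_j,m_{j+1}]$ meets $\LE(S^i[m_j,m_{j+1}])$. Let $\overline F_j(i,i')$ be the event that it meets $S^i[m_j,m_{j+1}]$. Both events belong to $\cF_{m_{j+1}}$.

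Restart the walks at time $m_j$. Their squared distances are then $O(m_j)$ in probability, so Lemma~\ref{lem:hit} applies with $(m,m')=(m_j\Lambda_j^3,m_{j+1})$ and $\theta\lesssim\varepsilon$. On $\mathcal S$, the event $F_j(i,i')$ coincides with the hitting event that defines $H$ in that lemma. Since $c(m)\sim1/(3Q(m))$, we obtain
\begin{equation}\label{eq:rate}
\Pp\bigl(F_j(i,i')\bigm|\cF_{m_j}\bigr)=\Theta(m_{j+1})-\Theta(m_j)+O(\varepsilon^{4/3})+o(1),
\end{equation}
where the last term tends to zero in mean.

On $\mathcal S$, the event $\overline F_j(i,i')$ implies the hitting event that defines $\overline H$, with either walk in the role of $S$. If two distinct pairs share a walk, condition on that walk. The Cauchy--Schwarz inequality and $\overline H^2\le\overline H^{3/2}$ show that both events $\overline F_j$ occur with probability $O(\varepsilon^{3/2})+o(1)$. For disjoint pairs, conditional independence gives $O(\varepsilon^2)+o(1)$. Thus, with probability $1-O(K\varepsilon^{1/2})-o(1)$, at most one pair of walks intersects in each epoch.

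\emph{Step 3: Wilson's algorithm.} Generate the rays of $x_1^n,\ldots,x_k^n$ using $S^1,\ldots,S^k$ in this order. Each walk is stopped on hitting the earlier branches. Work on the intersection of the likely events of Steps~1 and~2. Call $i$ \emph{active} at time $m_j$ if $S^i$ has not been stopped by then. All indices are active at time $m_1$.

An active walk $i'$ can be stopped in epoch $j$ only by the branch of an active walk $i<i'$. The pair $(i,i')$ is then the only one that intersects in this epoch, so $i$ is still active at time $m_{j+1}$. By Step~1, its branch agrees in this epoch with $\LE(S^i[m_j,m_{j+1}])$, outside the windows. Hence $i'$ is stopped on the branch of $i$ in epoch $j$ exactly when both are active at time $m_j$ and $F_j(i,i')$ occurs.

Start from the partition of $\{1,\ldots,k\}$ into singletons, and merge the classes of $i$ and $i'$ when this happens. Every class has exactly one active member. By \eqref{eq:rate} and the bound on two pairs, the conditional law of each step is within total variation $O(\varepsilon^{4/3})+o(1)$ of a step of Kingman's coalescent from time $\Theta(m_j)$ to time $\Theta(m_{j+1})$. The coalescent has no merger before $\Theta(m_1)$ with probability $1-O(\varepsilon)-o(1)$. We can therefore couple the two partitions so that they agree for all $j\le\ell$, with probability $1-O(K\varepsilon^{1/3})-o(1)$.

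\emph{Step 4: distances.} Suppose that the classes of $i$ and $i'$ merge in epoch $j$. The tree path from $x_i^n$ to $x_{i'}^n$ uses only vertices visited by time $m_{j+1}$, so its length is at most $k(m_{j+1}+1)$. Let $i''$ be the walk stopped in this epoch. All earlier attachments to its branch occur before window $j$, so the path contains $\eta^{i''}(m_j/2,m_j]$. By (iii), its length is at least $m_j/\log m_j-1$. Hence
\[
\Theta(m_j)-o(1)\le\Theta\bigl(d_\cU(x_i^n,x_{i'}^n)\bigr)\le\Theta(m_{j+1})+o(1).
\]
In the coupling, this quantity is within $O(\varepsilon)+o(1)$ of the coalescence time of $i$ and $i'$. The probability that the coalescent has more than one block at time $\Theta(m_\ell)$ tends to zero as $K\to\infty$, uniformly in large $n$. Letting $n\to\infty$, then $\varepsilon\to0$, and finally $K\to\infty$ completes the proof.
\end{proof}

\end{document}
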